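# Residue fields, nilpotence and thick subcategories for all noetherian $E_\infty$-rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mathew proved a residue field theorem, a nilpotence theorem and a thick subcategory theorem for *rational* $E_\infty$-rings with noetherian homotopy. We remove the rationality hypothesis. For every $E_\infty$-ring $A$ with $\pi_*A$ noetherian, there is exactly one homological residue field over each homogeneous prime of $\pi_*A$. A family of $A$-algebras detects nilpotence precisely when it sees every such prime. Thick subcategories of perfect modules correspond to specialization-closed sets of primes.

## 1. Introduction

Call an $E_\infty$-ring $A$ *noetherian* if the graded ring $\pi_*A$ is noetherian. Elements and ideals of graded rings are always homogeneous, and an *$A$-algebra* means an $E_1$-algebra.

For $\mathfrak p\in\operatorname{Spec}^h\pi_*A$, choose elements $x_1,\dots,x_d$ of even degree that generate an ideal with radical $\mathfrak p$. Put
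$$K_{\mathfrak p}=A_{\mathfrak p}\otimes_A A/x_1\otimes_A\cdots\otimes_A A/x_d,\qquad \operatorname{supp}R=\{\mathfrak p: K_{\mathfrak p}\otimes_AR\ne0\}.$$
We say that $\mathfrak p$ has *finite height* if $K(h)_*K_{\mathfrak p}\neq0$ for some Morava $K$-theory with $0\le h<\infty$.

### Previous results

Hovey, Palmieri and Strickland [HPSt, §6] conjectured that each $K_{\mathfrak p}$ has minimal Bousfield class. They classified thick subcategories conditionally on this conjecture.

For rational noetherian $A$, Mathew [M17] constructed residue fields, proved that they detect nilpotence, and classified the thick subcategories. Outside the rational case, the classification was known under additional hypotheses. Known cases include:

- discrete rings (Hopkins, Neeman [N]) and formal dg algebras [BIK];
- regular even periodic rings and rings such as $TMF$ [M15];
- cochains on various classes of spaces [BCHV, CG].

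More recently, Barthel–Hyslop–Ramzi [BHR] and Hyslop [Hy] obtained residue fields and nilpotence theorems for arbitrary rational $E_\infty$-rings. Burklund–Schlank–Yuan [BSY] constructed enough points for $T(h)$-local $E_\infty$-rings. Those results do not identify the points with the primes of $\pi_*A$.

### New results

**Theorem A.** *Let $A$ be any noetherian $E_\infty$-ring.*

1. *For all $A$-algebras $R,R'$ we have $\operatorname{supp}(R\otimes_AR')=\operatorname{supp}R\cap\operatorname{supp}R'$.*
2. *If $\mathfrak p$ has finite height, there is an $A$-algebra $\kappa(\mathfrak p)$ with $\pi_*\kappa(\mathfrak p)$ a graded field such that, for every $A$-algebra $R$, we have $\mathfrak p\in\operatorname{supp}R$ if and only if $\kappa(\mathfrak p)\otimes_AR\ne0$.*

**Theorem B.** *Let $A$ be any noetherian $E_\infty$-ring.*

1. *(Residue fields.) Balmer's comparison maps*
$$\operatorname{Spc}^{\mathrm h}(\operatorname{Perf}A)\to\operatorname{Spc}(\operatorname{Perf}A)\to\operatorname{Spec}^h\pi_*A$$
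*are homeomorphisms. In particular, there is exactly one homological residue field over each prime.*
2. *(Nilpotence.) Let $\{F_\alpha\}$ be $A$-algebras whose supports cover $\operatorname{Spec}^h\pi_*A$, and let $T$ be a ring object in $\operatorname{Ho}(\operatorname{Mod}_A)$. If $x\in\pi_*T$ is nilpotent in every $\pi_*(F_\alpha\otimes_AT)$, then $x$ is nilpotent. The covering condition is also necessary.*
3. *(Thick subcategories.) The assignment $Z\mapsto\{X:\operatorname{Supp}\pi_*X\subseteq Z\}$ is a bijection from specialization-closed subsets of $\operatorname{Spec}^h\pi_*A$ to thick subcategories of $\operatorname{Perf}A$.*

No assumption is made on characteristic, regularity, evenness or connectivity. For example, Theorem B applies to $C^*(X;k)$ for every space $X$ and commutative ring $k$ with $H^*(X;k)$ noetherian.

The height condition in Theorem A(2) cannot be dropped, which is why Theorem B(1) uses homological residue fields. Indeed, take $A=\mathbb F_p^{tC_p}$ with $p$ odd, so that $\operatorname{Mod}_A$ is the stable module category of $C_p$. A graded field would kill the square-zero class of degree $-1$, so it would give the Jordan block $J_2$ rank $2$. The relations $J_2\otimes J_i=J_{i-1}\oplus J_{i+1}$ would then give the zero object $J_p$ rank $p$.

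We do not classify localizing subcategories. In particular, we do not settle Mathew's question whether residue fields detect all nonzero modules.

### Method

As in [M17], we attach $E_\infty$-cells one at a time. Such attachments were studied at finite height in [BSY] and over $\mathbb F_p$ by Riedel [Ri]. They destroy noetherianity, so we preserve a weaker property: every element is nilpotent or a unit. Burklund's multiplicative quotients supply rings with this property.

The main point is that functions which are invariant on a cover descend after taking $p$-th powers. We prove this by comparing a linear lifting estimate (§3) with a sublinear vanishing curve (§4).

## 2. Conventions and cited results

Let $L$ be an $E_n$-ring with $n\ge3$. Its module category is $E_{n-1}$-monoidal, and $\pi_*L$ maps to the graded center of the homotopy of any $L$-algebra.

A map $L\to L'$ of $E_3$-rings is **faithful** if $L'\otimes_LR\neq0$ for every nonzero $L$-algebra $R$. Faithful maps compose.

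A nonzero graded-commutative ring is **nil-local** if every element is nilpotent or a unit. We call $L$ nil-local if $\pi_*L$ is. Localization at a minimal prime gives a nil-local ring. If $L$ is nil-local and $\pi_*L'$ is nonzero and flat over $\pi_*L$, then it is faithfully flat, so $L\to L'$ is faithful.

We use the following results.

**(I1) Quotients** [Bu, Theorems 1.4, 1.5]. If $P$ is an $E_n$-ring, $n\geq3$, and $g\in\pi_*P$ has even degree, then $P/g^N$ is an $E_{n-1}$-$P$-algebra for even $N\ge2n$. Hence an iterated tensor product of such quotients, indexed by a well-ordered set, is an $E_{n-2}$-$P$-algebra.

Also, if $A$ is $E_\infty$ and the cofiber of $v:I\to A$ has a right unital multiplication, then the cofiber of $v^{\otimes2}$ is an $A$-algebra.

**(I2) Nilpotence** [DHS, HS]. A nonzero $p$-local ring spectrum has nonzero $K(j)$-homology for some $0\le j\le\infty$.

We also use the quantitative form due to Hopkins and Smith [M18, §3]. For $I=\operatorname{fib}(\mathbb S\to MU)$, there is a function $e(k)=o(k)$ such that $I^{\otimes e(k)}\to\mathbb S$ becomes null after tensoring with $\tau_{\le k}\mathbb S_{(p)}$.

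**(I3) Small slopes** [Mi, AD, MW]. For each $\varepsilon>0$ there is a nonzero finite $p$-local spectrum whose mod $p$ Adams $E_2$-term vanishes above a line of slope $\varepsilon$.

**(I4) Free algebras.** The homotopy of the free $E_\infty$-$\mathbb F_p$-algebra $\mathbb F_p\{y\}$ is free graded-commutative, and polynomial if $p=2$. Its generators are certain iterated Dyer–Lashof operations on $y$ [BMMS, Ch. IX].

For a Lubin–Tate theory $E$ of height $h\geq1$, put
$$E\{y\}=\bigoplus_wL_{K(h)}\operatorname{Sym}_E^w(\Sigma^{|y|}E).$$
Each summand is finite free. For $|y|$ even, the Hopf algebra $\pi_*E\{y\}$ and its weightwise dual are polynomial on even classes. For $|y|$ odd, it is exterior on the suspensions of the polynomial generators for the even case. See [St, §§3, 5] and [Re, proof of Proposition 7.2].

**(I5) Points** [BSY]. For a $T(h)$-local $E_\infty$-ring, the $E_\infty$-maps to Lubin–Tate theories of algebraically closed fields jointly detect nilpotence of maps between compact modules. In particular, they detect nonzero compact modules.

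**(I6) Homological residue fields** [B20a, B20b]. Each $\mathcal B\in\operatorname{Spc}^{\mathrm h}(\operatorname{Perf}A)$ gives a monoidal, coproduct-preserving homological functor $h_{\mathcal B}$ from $\operatorname{Mod}_A$ to a locally coherent tensor category. Its values are flat. The finitely presented objects of the target have no nonzero proper Serre tensor ideal.

There are modules $E_{\mathcal B}$ with a right unital multiplication such that
$$h_{\mathcal B}(X)=0\iff E_{\mathcal B}\otimes_A X=0,\qquad E_{\mathcal B}\otimes_A E_{\mathcal B'}=0\quad(\mathcal B\ne\mathcal B').$$
A map out of a perfect module that is killed by every $h_{\mathcal B}$ is tensor-nilpotent. The map $\operatorname{Spc}^{\mathrm h}\to\operatorname{Spc}$ is surjective. So is $\operatorname{Spc}\to\operatorname{Spec}^h\pi_*A$ when $A$ is noetherian [B10, Theorem 7.3].

## 3. Lifting $p$-th powers at a linear rate

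**Lemma 3.1.** *Let $\cdots\to F^{j+1}\to F^j\to\cdots$ be a filtered $E_2$-ring with $p^m=0$ in $\pi_0F^0$. Let $f\in\pi_d(F^a/F^{a+1})$ with $d$ even. If $r$ is a power of $p$ and $q=p^mr$, then $f^q$ lifts to $\pi_{qd}(F^{qa}/F^{qa+r+1})$.*

*Proof.* The class $f$ is given by a map $z:S^{d-1}\to F^{a+1}$ together with a nullhomotopy of its image in $F^a$. We form the universal example in filtered spectra with an auxiliary grading, called *length*.

- Let $Z$ be the free $E_2$-algebra on a class $z$ of degree $d-1$, filtration $a+1$ and length $1$.
- Let $U$ be the $E_1$-$Z$-algebra obtained by freely adjoining a nullhomotopy of the image of $z$ in filtration $a$.
- Let $T$ be the free $E_1$-ring on a class $t$ of degree $d$, filtration $a$ and length $1$.

On associated graded objects, the class being killed is canonically null. Hence $\operatorname{gr}U=\operatorname{gr}Z\otimes\operatorname{gr}T$. There is a filtered $E_1$-map $U\to F$ sending $t$ to $f$.

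The length $q$ part $U_q$ has layers $Z_j\cdot t^{q-j}$ in filtration $qa+j$. Let $V_q$ be the subquotient formed by the layers $1\le j\le r$, and let $o_q\in\pi_{qd-1}V_q$ be the boundary of $t^q$. Define $V_r$ and $o_r$ in the same way. The obstruction to lifting $f^q$ is the image of $o_q$ in a group killed by $p^m$. So it suffices to show that $o_q$ is $p$-locally divisible by $p^m$.

Altering the tautological nullhomotopy by $1\otimes t$ defines a filtered $Z$-algebra map $U\to U\otimes T$. Its associated graded is the base change of the map $t\mapsto t\otimes1+1\otimes t$. Consider its component
$$\Delta:U_q\longrightarrow U_r\otimes t^{q-r}.$$
On the $j$-th layer, $\Delta$ is multiplication by $\binom{q-j}{q-r}$.

For $1\le j\le r$, write $q-j=(q-r)+(r-j)$. Here $r$ divides $q-r$, and $0\le r-j<r$. By Lucas's theorem the binomial coefficient is $1$ modulo $p$. Thus $\Delta$ is a $p$-local equivalence from $V_q$ to a suspension of $V_r$.

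Naturality of the boundary map gives
$$\Delta(o_q)=\binom qr o_r=p^m\binom{q-1}{r-1}o_r .$$
This proves the divisibility. ∎

## 4. Four covers

Fix a prime $p$. Let $B\to C$ be one of the following maps, where the last two send $y$ to $0$:
$$\text{(a) }\mathbb S\to MU,\qquad\text{(b) }\mathbb S\to\mathbb F_p,\qquad\text{(c) }\mathbb F_p\{y\}\to\mathbb F_p,\qquad\text{(d) }E\{y\}\to E.$$
In this section, tensor products of modules are over $B$. We write $C_*X=\pi_*(C\otimes X)$, $I=\operatorname{fib}(B\to C)$ and $I^sX=I^{\otimes s}\otimes X$.

In each case $C_*(C\otimes X)=H\otimes C_*X$ for a connected $\mathbb N$-graded Hopf algebra $H$:

- in (a), $H=\mathbb Z[b_1,b_2,\dots]$;
- in (b), $H$ is the dual Steenrod algebra;
- in (c) and (d), $H=\pi_*C\{\Sigma y\}$, over the base ring $\pi_*C$.

Thus $H$ is the tensor product of a polynomial algebra and an exterior algebra, on countably many generators. The two unit maps $C_*X\to H\otimes C_*X$ are $x\mapsto1\otimes x$ and the coaction $\psi$. We call $x$ *invariant* if they agree on $x$.

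Call an $E_3$-$B$-algebra $L$ **admissible** if it is nil-local, $p$ is nilpotent in it, and:

- in case (b), $K(j)_*L=0$ for all $j<\infty$;
- in cases (c) and (d), every element of the augmentation ideal of $\pi_*B$ is nilpotent in $\pi_*L$.

### Connective models

We work in graded spectra, with homotopy groups $\pi_\delta$ indexed by $\delta=(w,d)$, for weight $w$ and degree $d$.

In (a) and (b), put $B$ in weight $0$. In (c), give $y$ a positive weight greater than $-|y|$. In (d), give $y$ weight $1$. Define the *size* $\|\delta\|$ to be $w+d$ in (a)–(c), and $w$ in (d).

An object is *connective* if its homotopy vanishes in negative sizes. Connective objects are closed under tensor products, so connective cover is lax symmetric monoidal. The objects $B,C,I$ are connective. In (c) and (d), $I$ is concentrated in sizes $\ge1$.

For a $B$-module $X$, let $\tilde X$ be the connective cover of the graded $B$-module having $X$ in every weight. Let $\omega\in\pi_{(1,0)}\tilde L$ correspond to $1$. For an $L$-module $X$ we have
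$$C_*\tilde X[\omega^{-1}]=(C_*X)[\omega^{\pm1}].\tag{4.1}$$

**Proposition 4.1.** *Let $L$ be admissible and let $N$ be a connective $\tilde L$-module. For each $\varepsilon>0$ there is $b$ such that $\pi_\delta(I^sN)\to\pi_\delta(IN)$ is zero whenever $s\ge\varepsilon\|\delta\|+b$.*

*Proof.* **Case (a).** For $\delta=(w,d)$, these groups depend only on $X=\tau_{\le d}N_w$. Its homotopy lies in $[-w,d]$, so $X$ is a retract of $\tau_{\le\|\delta\|}\mathbb S_{(p)}\otimes X$. Now apply (I2).

**A reduction for the other cases.** Say that $X$ has an *$\varepsilon$-line* if there are $r,b$ such that $\pi_\delta(I^{s+r}X)\to\pi_\delta(I^sX)$ is zero for $s\ge\varepsilon\|\delta\|+b$. It suffices to show that $N$ has an $\varepsilon$-line.

As in [HPSm], this property is preserved by shifts, retracts and extensions. For an extension, one adds the two values of $r$.

Suppose the Adams $E_2$-term of $X$ vanishes in stem $\delta$ in all filtrations greater than $s$. Then the images of $\pi_\delta(I^{s+j}X)$ in $\pi_\delta(I^sX)$ agree for all $j\ge1$. If $X$ is a bounded-below $\tilde L$-module, these images vanish for large $j$. In (c) and (d) this follows from connectivity. In (b), the relevant truncation of $X_w$ has finitely many homotopy groups, all of bounded $p$-power torsion, so it is a finite extension of $\mathbb F_p$-modules.

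It therefore suffices to find a perfect $B$-module $P$ such that:

1. $N$ lies in the thick subcategory generated by the shifts of $P\otimes N$;
2. $\operatorname{Ext}_H(\pi_*C,C_*(P\otimes N))$ vanishes above a line of slope $\varepsilon$ with respect to size.

**Case (b).** Take $P$ from (I3). Condition 2 follows by filtering $C_*N$ by degree.

The ring $\tilde L_0=\tau_{\ge0}L$ is $K(j)$-acyclic for $j<\infty$. Its finite localization away from $P$ is also $K(\infty)$-acyclic, so it vanishes by (I2). Thus $\tilde L_0$ is a filtered colimit of modules $\tilde L_0\otimes P'$ with $P'\in\operatorname{thick}(P)$. By compactness it is a retract of one of them. This gives condition 1.

**Case (c), and case (d) with $|y|$ even.** For $\theta$ in the augmentation ideal of $\pi_*B$, the map $C_*(B/\theta)\to H$ sends the top cell to the suspension $\sigma\theta$.

There are elements $x_i=\sigma\theta_i$, with sizes tending to infinity, such that the monomials $\prod x_i^{a_i}$ with $0\le a_i<e_i$ form a basis of $H$. Namely, take the exterior generators, with $e_i=2$, and the $p^j$-th powers of the polynomial generators, with $e_i=p$. They are suspensions by (I4). In (c) this uses that suspension commutes with Dyer–Lashof operations, and that these $p$-th powers are such operations.

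Put $P_i=\operatorname{Sym}^{e_i-1}(B/\theta_i)$. This is a summand of a tensor power, so it is perfect. The map $P_i\to C$ identifies $C_*P_i$ with the span of $1,x_i,\dots,x_i^{e_i-1}$.

We claim that $\operatorname{thick}(P_i)$ contains $B/\beta_i$ for some $\beta_i$ of positive weight. If $e_i=2$, take $\beta_i=\theta_i$. Otherwise we use a construction going back to Toda. Insertion of the bottom cell and projection to the top cell give maps
$$\operatorname{Sym}^{p-2}(B/\theta_i)\to P_i,\qquad P_i\to\Sigma^{|x_i|}\operatorname{Sym}^{p-2}(B/\theta_i).$$
On $C_*$ these are the inclusion and a unit multiple of $d/dx_i$. By the Hurewicz theorem, the cofiber of the first is a shift of $B$, and the fiber of the second is $B$. The composite of the two connecting maps is the required $\beta_i$.

Each $\beta_i$ is nilpotent in $\pi_*\tilde L$. Hence condition 1 holds for $P=\bigotimes_{\|x_i\|\le\lambda}P_i$, for any $\lambda$.

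Let $Q=C_*P$, and let $Q'\subseteq H$ be the product of the remaining $C_*P_i$. Multiplication $Q\otimes Q'\to H$ is an isomorphism of comodules. With $\bar Q'=Q'/\pi_*C$, we get an exact sequence
$$0\to Q\to H\to Q\otimes\bar Q'\to0$$
that splits over $\pi_*C$. Splicing gives a resolution of $Q\otimes C_*N$ by the extended comodules $H\otimes\bar Q'^{\otimes s}\otimes C_*N$.

So $\operatorname{Ext}^s$ vanishes in internal sizes below $\lambda s$, and hence in stems of size below $(\lambda-1)s$. Taking $\lambda$ large gives condition 2.

**Case (d) with $|y|$ odd.** Take $P=B$. By (I4), the dual of $H$ is polynomial, on generators dual to classes of weights $w_1\le w_2\le\cdots$ tending to infinity. The Koszul resolution shows that $\operatorname{Ext}^s_H(E_*,C_*N)$ vanishes in weights below $w_1+\dots+w_s$. This sum grows faster than any linear function of $s$. ∎

**Proposition 4.2.** *Let $L$ be admissible.*

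1. *The map $L\to C\otimes L$ is faithful.*
2. *Every invariant $f\in C_*L$ of even degree has a power in the image of $\pi_*L$.*

*Proof.* (1) Let $R$ be an $L$-algebra with $C\otimes R=0$. By (4.1), some $\omega^j$ dies in $C_*\tilde R$, so it lifts to $I\tilde R$. Then $\omega^{js}$ lifts to $I^s\tilde R$. Proposition 4.1 with $\varepsilon j<1$ shows that $\omega^{js}=0$ for large $s$. Hence $R=0$.

(2) By (4.1), some $\omega^jf$ comes from an invariant $\tilde f\in\pi_\delta(C\otimes\tilde L)$, with $\delta=(w,d)$. Let $X^\bullet$ be the underlying ungraded cosimplicial ring of $C^{\otimes(\bullet+1)}\otimes\tilde L$. Consider the filtered $E_2$-ring
$$F^a=\operatorname{Tot}\tau_{\ge a}X^\bullet.$$
Invariance says that $\tilde f\in\pi_d(F^d/F^{d+1})$. If $p^m=0$ in $\pi_0L$, the same holds in $\pi_0F^0$.

Let $r$ be a power of $p$ and $q=p^mr$. By Lemma 3.1, $\tilde f^q$ lifts to $\pi_{qd}\operatorname{Tot}\tau_{[qd,qd+r]}X^\bullet$. The spectrum $\operatorname{Tot}_r\tau_{>qd+r}X^\bullet$ is $(qd+1)$-connective. So $\tilde f^q$ lifts to
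$$\operatorname{Tot}_rX^\bullet=\operatorname{cofib}(I^{r+1}\tilde L\to\tilde L).$$

Therefore the boundary of $\tilde f^q$ in $\pi_*(I\tilde L)$ comes from $\pi_*(I^{r+1}\tilde L)$. It has size at most $p^mr\|\delta\|$. Choose $\varepsilon$ with $\varepsilon p^m\|\delta\|<1$. By Proposition 4.1, the boundary vanishes for large $r$. Thus $\tilde f^q$ comes from $\pi_*\tilde L$, and $f^q$ comes from $\pi_*L$. ∎

The next proof is modeled on the Kostant–Rosenlicht argument for unipotent group actions.

**Proposition 4.3.** *Let $L$ be admissible, and let $\eta$ be any minimal prime of $C_*L$. Then $L\to(C\otimes L)_\eta$ is a faithful map to a nil-local ring.*

*Proof.* Let $R\neq0$ be an $L$-algebra. Let $J\subseteq C_*L$ be the ideal of elements that become nilpotent in $C_*R$. It suffices to show that every element of $J$ is nilpotent, since then nothing outside $\eta$ dies in $C_*R$.

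Write $\psi(x)=\sum_\mu\mu\otimes x_\mu$ in the monomial basis of $H$, so that $x_1=x$. Let $\ell(x)$ be the largest $\mathbb N$-grading of a monomial that occurs. Coassociativity gives $\ell(x_\mu)<\ell(x)$ for $\mu\ne1$.

Suppose $x\in J$ is not nilpotent, and choose it with $\ell(x)$ minimal. Then $\psi(x)$ is nilpotent in $H\otimes C_*R$. Set the exterior generators of $H$ to zero. The coefficients of a nilpotent polynomial are nilpotent, so $x_\mu\in J$ for every purely polynomial monomial $\mu$. By minimality these $x_\mu$ are nilpotent for $\mu\ne1$.

It follows that $\psi(x)-1\otimes x$ is nilpotent. Since $p$ is nilpotent, $x^{2p^a}$ is invariant for large $a$. By Proposition 4.2(2), a power of $x$ comes from $\pi_*L$. That element is not nilpotent, so it is a unit. Thus $C_*R=0$, contradicting Proposition 4.2(1). ∎

## 5. Attaching cells over a nil-local ring

**Lemma 5.1.** *Let $P$ be an $E_n$-ring, $n\ge5$, with $\pi_*P=\Lambda[t_1,t_2,\dots]\otimes\mathcal E$. Here $\Lambda$ is nil-local and $\mathcal E$ is an exterior algebra. Let $R\ne0$ be a $P$-algebra. Then there is a nil-local $E_{n-2}$-$P$-algebra $P'$ such that $\pi_*P'$ is flat over $\Lambda$ and $P'\otimes_PR\ne0$.*

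*Proof.* We construct $E_{n-2}$-$P$-algebras $P=P_0\to P_1\to\cdots$ with
$$P_i\otimes_PR\ne0,\qquad \pi_*P_i=\Lambda_i[t_{i+1},\dots]\otimes\mathcal E.$$
Each $\Lambda_i$ will be nil-local, flat over $\Lambda$, and a localization of a quotient of $\Lambda[t_1,\dots,t_i]$.

If all monic polynomials in $\Lambda_{i-1}[t_i]$ act invertibly on $P_{i-1}\otimes_PR$, invert them to obtain $P_i$.

Otherwise choose a monic $g$ of least degree in $t_i$ that does not act invertibly. By minimality it is irreducible modulo the nilradical of $\Lambda_{i-1}$. A unit multiple of $g$ lifts to some $g'\in\pi_*P$. Using (I1), put
$$P_i=P_{i-1}\otimes_PP/(g')^{4n}.$$
Then $\Lambda_i=\Lambda_{i-1}[t_i]/(g^{4n})$ is nil-local and free over $\Lambda_{i-1}$. Also $P_i\otimes_PR\ne0$, since it is the cone of a non-invertible map.

Take $P'=\operatorname{colim}P_i$. A filtered colimit of nonzero rings is nonzero. ∎

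An *$r$-cell algebra* over an $E_\infty$-ring $D$ is one obtained by $r$ successive $E_\infty$-quotients $D_i\to D_i/\!/y_i$, with $y_i\in\pi_*D_i$.

**Theorem 5.2.** *Let $k$ be $\mathbb F_p$ or a Lubin–Tate theory, with maximal ideal $\mathfrak m\subset\pi_0k$. Let $D$ be an $E_\infty$-$k$-algebra and $D'$ an $r$-cell algebra over $D$. Let $L$ be a nil-local $E_n$-$D$-algebra in which $\mathfrak m$ is nilpotent, with $n\ge2r+3$. If $L\otimes_DD'\ne0$, then $L\to L\otimes_DD'$ is faithful.*

*Proof.* We induct on $r$, the case $r=0$ being trivial. Let $D_1=D/\!/y$ be the first stage, and let $B=k\{y\}\to C=k$.

Then $L$ is an $E_n$-$B$-algebra, and $L\otimes_DD_1=L\otimes_BC$. In the Lubin–Tate case, $B$ differs from the uncompleted free algebra by a $K(h)$-equivalence. This makes no difference here, because $L$ is both $\mathfrak m$-complete and $\mathfrak m$-torsion.

The augmentation ideal of $\pi_*B$ dies in the nonzero ring $L\otimes_DD'$. Its elements are therefore not units in $\pi_*L$, so they are nilpotent. Thus $L$ is admissible. Proposition 4.3 gives a faithful map
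$$L\to L_1=(L\otimes_DD_1)_\eta$$
with $L_1$ nil-local.

The existing map $D_1\to L_1$ need not be compatible with $D'$, so we choose a new one. Put $P=L_1\otimes_DD_1$, and regard it as a $D_1$-algebra through the **second** factor. Then $\pi_*P=\pi_*L_1\otimes_{\pi_*k}H$. By faithfulness of $L\to L_1$,
$$P\otimes_{D_1}D'=L_1\otimes_L(L\otimes_DD')\ne0.$$

Lemma 5.1 gives a nil-local $E_{n-2}$-$P$-algebra $L_2$ that is flat over $L_1$ and satisfies $L_2\otimes_{D_1}D'\ne0$. By induction, $L_2\to L_2\otimes_{D_1}D'$ is faithful. So the composite
$$L\to L_1\to L_2\to L_2\otimes_{D_1}D'$$
is faithful. It factors through $L\otimes_DD'$, which proves the theorem. ∎

**Lemma 5.3.** *Let $D\to D''$ be a map of $E_\infty$-rings, and let $R$ be a $D$-algebra with $R\otimes_DD''=0$. Then $D\to D''$ factors through an $r$-cell algebra $D'$, for some $r$, with $R\otimes_DD'=0$.*

*Proof.* Write $D''$ as a filtered colimit of modules $Y$ obtained from $D$ by attaching finitely many module cells. The unit of $R$ dies in some $R\otimes_DY$. Let $D'$ be the free $E_\infty$-$D$-algebra on the pointed module $D\to Y$. This left adjoint turns each module cell into an $E_\infty$-cell. ∎

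## 6. Proof of Theorem A

Fix $\mathfrak p$, replace $A$ by $A_{\mathfrak p}$, and write $K=K_{\mathfrak p}$. The inclusion $\subseteq$ in part (1) is clear.

At a prime of finite height, part (2) implies part (1), because all modules over $\kappa(\mathfrak p)$ are free. By the same freeness, to prove part (2) it suffices to find a graded-field algebra $\kappa(\mathfrak p)$ such that, for all $A$-algebras $R$,
$$K\otimes_AR\ne0\implies\kappa(\mathfrak p)\otimes_AK\otimes_AR\ne0.\tag{6.1}$$

If $\mathfrak p$ has residue characteristic zero, then $A$ is rational. Mathew's residue fields $\kappa(\mathfrak q)$ at the homogeneous primes detect nonzero rings [M17, §5.4], and only $\kappa(\mathfrak p)$ is nonzero on $K$. Applying this to $\operatorname{End}_A(K)\otimes_AR$ gives (6.1).

From now on, $\mathfrak p$ contains a prime number $p$. Call an $A$-algebra $L$ a **test algebra** if, for all $A$-algebras $R$,
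$$L\otimes_AR=0\iff K\otimes_AR=0.$$
A faithful extension of a test algebra is a test algebra. Taking $R=A[1/p]$ shows that $p$ is nilpotent in any test algebra.

**Lemma 6.1.** *For every $n\geq 3$ there is a nil-local $E_n$-$A$-algebra that is a test algebra.*

*Proof.* Suppose $\pi_*X$ is finitely generated and $x\in\pi_*A$ has even degree. The kernels of the powers of $x$ on $\pi_*X$ stabilize. Hence, for $j\gg N$, the map $\pi_*(X/x^j)\to\pi_*(X/x^N)$ lands in the image of $\pi_*X$.

Apply this successively to $x_1,\dots,x_d$, with large even exponents. By (I1) we obtain $E_n$-$A$-algebras
$$K''=A/(x_1^{j_1},\dots,x_d^{j_d}),\qquad K'=A/(x_1^N,\dots,x_d^N).$$
They come with a unit-preserving module map $K''\to K'$ whose image on homotopy lies in the image of $\pi_*A$. Both generate the same thick subcategory as $K$.

The ring $\pi_*K''$ has finite length over $\pi_*A$, so it is a finite product of nil-local rings. The corresponding idempotents sum to $1$, and $\pi_0A$ is local. So one of them, say $e$, maps to a unit of $\pi_0K'$.

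Put $L=K''[e^{-1}]$. If $L\otimes_AR=0$, then $e$ dies in $K''\otimes_AR$. A unit then dies in $K'\otimes_AR$, so $K\otimes_AR=0$. The converse holds because $L$ is a retract of $K''$. ∎

**Lemma 6.2.** *Let $k=\mathbb F_p$ if $\mathfrak p$ has infinite height. If instead $K(h)_*K\ne0$ with $h<\infty$, let $k$ be a Lubin–Tate theory of height $h$. For every $n\geq 3$ there is a nil-local $E_n$-$(k\otimes A)$-algebra that is a test algebra and in which $\mathfrak m$ is nilpotent.*

*Proof.* Start with $L$ from Lemma 6.1. The test property gives $K(j)_*L=0$ if and only if $K(j)_*K=0$. At infinite height, apply Proposition 4.3 to the cover (b).

At finite height, apply it to the cover (a). This gives a nil-local test algebra $L_1$ over $MU$ with $K(h)_*L_1\ne0$. In $K(h)_*L_1$, the classes $p,v_1,\dots,v_{h-1}$ vanish and $v_h$ is a unit. Since $L_1$ is nil-local, the invariant ideal $I_h=(p,v_1,\dots,v_{h-1})$ is nilpotent in $\pi_*L_1$.

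By Landweber exactness, $\pi_*(k\otimes L_1)$ is flat over $\pi_*L_1$. It is nonzero, and $\mathfrak m$ generates the same ideal in it as $I_h$. Localize it at a minimal prime. ∎

In the rest of this section, we replace each given algebra $R$ with $K\otimes_AR\ne0$ by $\operatorname{End}_A(K)\otimes_AR$.

### Finite height

Apply (I5) to the $T(h)$-localization of $K\otimes V$, where $V$ is a finite spectrum of type $h$. This gives an $E_\infty$-map $A\to E'$ to a Lubin–Tate theory of height $h$ with $K\otimes_AE'\ne0$.

We claim that $R\otimes_AE'\ne0$. Otherwise Lemma 5.3 gives an $r$-cell algebra $A\to D'\to E'$ with $R\otimes_AD'=0$. Choose $L$ as in Lemma 6.2 with $n\ge2r+3$. Both $L\otimes_AR$ and $L\otimes_AD'$ are nonzero. Theorem 5.2, applied to $k\otimes A\to k\otimes D'$, gives $L\otimes_AR\otimes_AD'\ne0$. This is a contradiction.

By invariance of $I_h$, the maximal ideal $\mathfrak m'$ of $\pi_0E'$ is nilpotent in $L\otimes_AE'$. The test property gives $K\otimes_AE'[1/x]=0$ for all $x\in\mathfrak m'$. So the nonzero module $R\otimes_AE'$ is $\mathfrak m'$-torsion, and it remains nonzero modulo $\mathfrak m'$. The periodic Morava $K$-theory $\kappa(\mathfrak p)=E'/\mathfrak m'$ therefore satisfies (6.1).

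### Infinite height

Suppose that $\mathfrak p$ lies in the supports of $R$ and $R'$, but
$$R\otimes_AR'=(R\otimes R')\otimes_{A\otimes A}A=0.$$
Lemma 5.3 gives an $r$-cell algebra $A\otimes A\to D'\to A$ with
$$(R\otimes R')\otimes_{A\otimes A}D'=0.\tag{6.2}$$

Choose $L$ as in Lemma 6.2 with $n\ge2r+5$. Write $\Lambda=\pi_*L$, with maximal ideal $\mathfrak n$ and graded residue field $\kappa$. Put $P=L\otimes_{\mathbb F_p}L$, an $E_n$-algebra over $\mathbb F_p\otimes A\otimes A$.

Choose a maximal algebraically independent set of even-degree elements of $\kappa$, and lift it to $\{t_\alpha\}\subset\Lambda$. These lifts generate a graded subfield $F\subset\Lambda$, and $\kappa$ is algebraic over $F$.

Put $u_\alpha=t_\alpha\otimes1-1\otimes t_\alpha$. Let $\mathfrak q$ be the kernel of the multiplication map $\Lambda\otimes\Lambda\to\kappa$. Using (I1), define the $E_{n-2}$-$P$-algebra
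$$P'=\bigl(P/(u_\alpha^{2n})_\alpha\bigr)_{\mathfrak q}.$$

The $u_\alpha^{2n}$ form a regular sequence in $F\otimes F$. For $L$-modules $M$ and $M'$, the module $\pi_*M\otimes\pi_*M'$ is free over $F\otimes F$. Hence
$$\pi_*\bigl(P'\otimes_P(M\otimes_{\mathbb F_p}M')\bigr)=\bigl((\pi_*M\otimes\pi_*M')/(u_\alpha^{2n})_\alpha\bigr)_{\mathfrak q}.\tag{6.3}$$

We check three properties.

1. **$P'$ is nil-local.** By (6.3), modulo a nil ideal, $\pi_*P'$ is the localization of $\kappa\otimes_F\kappa$ at a prime. The ring $\kappa\otimes_F\kappa$ is integral over $F$, so all its primes are minimal.

2. **$P'\otimes_{A\otimes A}D'\neq0$.** Multiplication $P\to L$ factors through $P\otimes_{A\otimes A}A$, so this ring maps to $P'\otimes_PL$. In $L$, each $u_\alpha$ becomes zero and each element outside $\mathfrak q$ becomes a unit. Thus $\pi_*L$ injects into $\pi_*(P'\otimes_PL)$.

3. **$P'\otimes_{A\otimes A}(R\otimes R')\neq0$.** Apply (6.3) to the nonzero algebras $M=L\otimes_AR$ and $M'=L\otimes_AR'$. The right side surjects onto
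$$(\pi_*M/\mathfrak n\pi_*M)\otimes_\kappa(\pi_*M'/\mathfrak n\pi_*M').$$
Both factors are nonzero, because $\mathfrak n$ is nil and graded-central.

Theorem 5.2, applied to $P'$, now contradicts (6.2). This completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

Tensor products in this section are over $A$.

Let $W=\operatorname{cofib}(v:I\to A)$ have a right unital multiplication. By (I1), $R=\operatorname{cofib}(v^{\otimes2})$ is an $A$-algebra. It is an extension of $W$ by $I\otimes W$. Also $W$ is a retract of $W\otimes R$, because $W\otimes v=0$. So $W$ and $R$ have the same Bousfield class, and Theorem A(1) applies to the objects $E_{\mathcal B}$ of (I6).

**Parts (1) and (3).** Suppose $\mathcal B$ lies over $\mathfrak p$. Then $h_{\mathcal B}$ inverts the elements outside $\mathfrak p$ and is nonzero on $A/x_1\otimes\cdots\otimes A/x_d$. Hence $\mathfrak p\in\operatorname{supp}E_{\mathcal B}$.

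If $\mathcal B'$ also lies over $\mathfrak p$, Theorem A gives $E_{\mathcal B}\otimes E_{\mathcal B'}\ne0$, so $\mathcal B=\mathcal B'$. The two comparison maps are surjective by (I6), so both are bijective.

For a perfect module $X$ we have
$$h_{\mathcal B}(X)\ne0\iff(\pi_*X)_{\mathfrak p}\ne0.$$
The forward implication is clear. For the converse, Nakayama's lemma gives $K_{\mathfrak p}\otimes X\ne0$, and Theorem A then gives $E_{\mathcal B}\otimes\operatorname{End}_A(X)\ne0$.

The supports of perfect modules form a basis of closed sets in both spectra. We have just shown that they correspond to closed subsets of $\operatorname{Spec}^h\pi_*A$. So the comparison maps are homeomorphisms.

Every thick subcategory of $\operatorname{Perf}A$ is a radical tensor ideal. Balmer's classification [B05] therefore gives part (3).

**Part (2).** Given $\mathcal B$, choose $F=F_\alpha$ whose support contains the prime below $\mathcal B$. By Theorem A, $h_{\mathcal B}(F)\ne0$.

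We claim that the unit $\mathbf 1\to h_{\mathcal B}(F)$ is a monomorphism. Its kernel is annihilated by the flat ring $h_{\mathcal B}(F)$. The finitely presented objects annihilated by this ring form a proper Serre tensor ideal, so they are zero. By local coherence, the kernel is zero.

Let $Y=T[x^{-1}]$ be the telescope. By hypothesis $F\otimes Y=0$. The flat object $h_{\mathcal B}(Y)$ embeds in $h_{\mathcal B}(F\otimes Y)$, so it vanishes. This holds for every $\mathcal B$, so the map $A\to Y$ is tensor-nilpotent by (I6).

By compactness, $(x^j)^{\otimes m}=0$ in $\pi_*(T^{\otimes m})$ for some $j,m$. Multiplying gives $x^{jm}=0$.

Conversely, suppose $\mathfrak p$ lies in no $\operatorname{supp}F_\alpha$. Then every $F_\alpha$ annihilates the nonzero ring $\operatorname{End}_{A_{\mathfrak p}}(K_{\mathfrak p})$, so the family does not detect nilpotence. ∎
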